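\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\codim}{\operatorname{codim}}

\title{Parity Queries Are Optimal in the Message Passing Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose $k$ players hold vectors $x_1,\dots,x_k\in\F_2^n$ and want to
compute $f(x_1+\dots+x_k)$. They can run a parity decision tree for
$f$, paying $O(k)$ bits per query. We prove that this is optimal for
\emph{every} $f$, total or partial, once there are logarithmically many
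players. If $f$ has randomized parity decision tree complexity $r$ and
$k\ge\max(4,\log r)$, its randomized communication complexity is
$\Theta(kr)$ in the co-ordinator model, on every connected network, and
even on a shared blackboard. For every $k\ge4$ the lower bound is
$\Omega(kr^{1-O(1/k)})$. The deterministic analogues also hold.

The bounds come from a simulation of arbitrary interactive protocols.
When $k$ is large compared with $\log C$, it reproduces the transcript
of a $C$-bit protocol using $(1+o(1))C/k$ parity queries in
expectation. The analysis rests on an entropy contraction inequality,
which we derive from the polynomial Freiman--Ruzsa theorem.
\end{abstract}

\section{Introduction}

In the message passing model, $k$ players hold private inputs and talk
over point-to-point channels. The cost of a protocol is the total
number of bits sent. The most studied case is the co-ordinator model of
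Dolev and Feder \cite{DF}, where each player is linked only to a central
node that has no input.

Tight randomized lower bounds in this model have mostly been found one
problem at a time. Phillips, Verbin and Zhang \cite{PVZ} and Woodruff
and Zhang \cite{WZ} handled many problems by symmetrization, which
reduces each to a suitable two-party problem. Braverman et al.\
\cite{BEOPV} developed an information cost measure that settles
Set-Disjointness. Chattopadhyay and Mukhopadhyay \cite{CM} extended it
to prove an $\Omega(kn)$ bound for Tribes. In each case a naive protocol
turned out to be optimal, and a hard distribution had to be designed to
show it. One would like a general theorem that identifies the optimal
protocol for all problems of a given form.

We prove such a theorem for the problems whose answer depends on the sum
of the inputs over $\F_2$. For a partial Boolean function $f$ on
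$\F_2^n$, define the \emph{XOR function}
\[
  f^{\oplus k}(x_1,\dots,x_k)=f(x_1+\dots+x_k).
\]
Any question about a vector, matrix or graph that is updated modulo 2
at $k$ sites has this form. The naive protocol here is adaptive linear
sketching. A parity of the sum is the sum of the players' parities, so
each query of a parity decision tree costs $O(k)$ bits. Write
$R^\oplus(f)$ for the randomized parity decision tree complexity of $f$.
Can non-linear messages and unlimited interaction beat
$k\,R^\oplus(f)$?

\begin{theorem}\label{thm:main}
There is an absolute constant $A$ such that the following holds. Let $f$
be a non-constant partial Boolean function on $\F_2^n$, let
$r=R^\oplus(f)$, and let $k\ge4$. In the co-ordinator model, in the
blackboard model, and on every connected network of $k$ players, the
public-coin bounded-error communication complexity satisfies
\[
  \Omega\big(k\,r^{k/(k+A)}\big)\ \le\ R(f^{\oplus k})\ \le\ O(kr).
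\]
In particular, $R(f^{\oplus k})=\Theta(k\,R^\oplus(f))$ if $k\ge\log r$.
The same statements hold for deterministic protocols and deterministic
parity decision trees.
\end{theorem}

None of the constants depends on $n$, and the number of rounds is
unrestricted. Since $r\le n$, any $k\ge\log n$ gives the tight bound for
all $f$ at once.

Theorem~\ref{thm:main} follows from a simulation of whole transcripts,
which applies equally to search and sampling problems. Let $\mu_z$ be
the uniform distribution on the $k$-tuples with sum $z$.

\begin{theorem}\label{thm:sim}
Let $\Pi$ be a $k$-player blackboard protocol of cost $C\ge1$ on inputs
from $\F_2^n$, and let $0<\epsilon\le1/2$. In each case below there is a
randomized parity decision tree that, on every input $z$, outputs a
sample within statistical distance $\epsilon$ of the transcript of $\Pi$
on $\mu_z$, making at most $q$ queries in expectation.
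\begin{enumerate}
\item $k\ge4$ and $q=A\,(C/k)\,(C/\epsilon)^{A/k}$, where $A$ is an
absolute constant.
\item $0<\delta<1$, $k\ge A_\delta\log(C/\epsilon)$ and
$q=C/((1-\delta)k)$, where $A_\delta$ depends only on $\delta$.
\end{enumerate}
\end{theorem}

A parity query costs exactly $k$ bits on the blackboard, so in the
second case even the leading constant is optimal.

Theorem~\ref{thm:main} also gives lossless lifting from ordinary
decision trees, with three bits per player for each variable. For every
Boolean function $g$, the complexity $R^\oplus(g\circ\mathsf{MAJ}_3)$ is
within a constant factor of the randomized query complexity $R^{dt}(g)$
\cite{BI,PS}. Hence
$R\big((g\circ\mathsf{MAJ}_3)^{\oplus k}\big)=\Theta(k\,R^{dt}(g))$
whenever $k\ge\max(4,\log R^{dt}(g))$.

We note two limits of these results. For fixed $k$ we obtain the
exponent $1-O(1/k)$ and not $1$. Also, the functions in \cite{BEOPV,CM}
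combine the players' bits by AND, so the bounds proved there are not
special cases of ours.

\section{Overview \& comparison with previous work}

\noindent\textbf{Brief Summary:}
The simulation keeps, for each player, the set of inputs that are still
possible. When the players have jointly revealed a lot about some space
of parities, it queries those parities. Each query uses up $\Omega(k)$
revealed bits, which accounts for the factor $k$. Afterwards little is
known about any space of parities, and we call the inputs \emph{spread}.
The main step shows that adding a spread variable to any independent
variable shrinks the entropy deficiency of the latter by a constant
factor. Therefore $O(\log C)$ spread inputs have an almost uniform sum,
and the transcript hardly depends on the unqueried part of $z$.

\smallskip
\noindent\textbf{More Detailed Account:}
The closest earlier result is due to Hosseini, Lovett and Yaroslavtsev
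\cite{HLY}, following work on linear sketches in \cite{LNW,KMSY}. They
turn a \emph{one-way} protocol with $\Theta(n)$ players and $c$ bits per
player into a linear sketch of size $O(c)$. Theorem~\ref{thm:main}
treats arbitrary interaction, for which adaptive sketches are needed,
and requires exponentially fewer players. For \emph{deterministic}
protocols and total functions, polynomial relations with parity decision
trees were proved by Yao \cite{Yao} for four players and by Hatami,
Hosseini and Lovett \cite{HHL} for two. In the co-ordinator model,
symmetrization gives a lower bound of $k$ times the two-party complexity
of the XOR function, but leaves that complexity undetermined. The
two-party randomized lifting theorems of \cite{GPW,CFKMP} need gadgets
whose size grows with $n$.

The Fourier-analytic approach of \cite{HLY} needs many players for the
following reason. Once the large Fourier coefficients are removed, each
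new summand divides the $\ell_2$ distance from uniform by a constant.
That distance may be exponentially large at the start. We instead divide
the entropy deficiency, which is on the scale of its logarithm, by a
constant.

The proof of this contraction has three steps. We first study the
fraction of the deficiency of a variable that survives when it is added
to a copy of itself. Unless a subspace is responsible for that fraction,
one of three simple operations increases it (Lemma~\ref{lem:step}).
Since it cannot exceed one, it must be small (Lemma~\ref{lem:ratio}).
Next we bound the deficiency of $\sX+\sY$ when $\sY$ is spread
(Lemma~\ref{lem:two}). Finally we cut an arbitrary $\sY$ into spread
layers and sum over the layers (Theorem~\ref{thm:contract}).

Several ingredients are borrowed. Querying in order to restore
pseudorandomness is the density-restoring method of \cite{GLMWZ,GPW}.
The operations of summing and of conditioning on a sum, and the argument
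with four copies in Lemma~\ref{lem:step}, come from the proof of the
polynomial Freiman--Ruzsa theorem by Gowers, Green, Manners and Tao
\cite{GGMT}. Cohen \cite{Cohen} used their operations outside the regime
of small doubling. The layers form a Harder--Narasimhan type filtration.
The contraction inequality is a tool here, and we claim no priority for
it. Our contribution is Theorems~\ref{thm:main} and~\ref{thm:sim}.

\section{Preliminaries}

\textbf{Communication complexity.}
In the blackboard model every bit is seen by all players. In a network
the $k$ players are the vertices of a connected graph and send bits
along its edges. In every model, the bits sent so far and the public
coins determine who speaks next and to whom, so silence carries no
information. At the end they determine the output. Writing every message
on the board turns a co-ordinator or network protocol into a blackboard
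protocol of no greater cost. Here the co-ordinator's coins are made
public, and its messages then need not be written. Lower bounds for
public coins also hold for private coins.

A parity decision tree adaptively queries linear forms of its input
$z\in\F_2^n$. Both $R$ and $R^\oplus$ refer to worst-case cost and error
at most $1/3$ on every input in the domain.

\smallskip
\noindent\textbf{Information theory.}
Logarithms are to base 2, and random variables take finitely many
values. We write $\h$ for entropy and $\I$ for mutual information. Let
$G$ be a finite vector space over $\F_2$. For a subspace $H\le G$, let
$\pi_H:G\to G/H$ be the quotient map.

A \emph{source} $\sX=(X\mid S)$ over $G$ consists of a \emph{value}
$X\in G$ and a jointly distributed \emph{label} $S$. Its
\emph{deficiency} is
\[
  \D(\sX)=\dim G-\h(X\mid S).
\]
Let $\sY=(Y\mid T)$ be another source. The following operations always
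use independent copies.
\begin{itemize}
\item The \emph{sum} is $\sX+\sY=(X+Y\mid S,T)$.
\item The \emph{power} is
$\sY^m=(Y_1\mid Y_1+Y_2,\dots,Y_1+Y_m,\,T_1,\dots,T_m)$.
\item The \emph{quotient} is $\sX/H=(\pi_HX\mid S)$, a source over
$G/H$.
\item The \emph{restriction} is $\sX|_H=(P_HX\mid S,\pi_HX)$, a source
over $H$. Here $P_H$ is a linear projection onto $H$. Another choice of
$P_H$ shifts the value by a function of the label, which changes no
deficiency.
\end{itemize}

\begin{definition}
A source $\sX$ is \emph{$\theta$-spread} if
$\D(\sX/H)\le\theta\codim H$ for all $H\le G$. Sources
$\sX_1,\dots,\sX_k$ are \emph{jointly $\theta$-spread} if
$\sum_j\D(\sX_j/H)\le\theta k\codim H$ for all $H\le G$.
\end{definition}

Let $U$ be uniform on $G$. An \emph{observation through $\sX$} is a pair
$(U+X,S)$, with $(X,S)$ independent of $U$. Different observations use
the same $U$ and independent copies of their sources.

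\begin{lemma}\label{lem:basic}
Let $O$ and $O'$ be observations through $\sX$ and $\sY$, and let
$K\le H\le G$.
\begin{enumerate}
\item[(a)] $\D((\sX|_H)/K)=\D(\sX/K)-\D(\sX/H)$. In particular,
$\D(\sX)=\D(\sX/H)+\D(\sX|_H)$.
\item[(b)] $\D(\sX+\sY)\le\min(\D(\sX),\D(\sY))$, and
$\D(\sX+\sY)\le\D(\sX/H+\sY/H)+\D(\sX|_H+\sY|_H)$.
\item[(c)] $\I[\pi_HU:O]=\D(\sX/H)$ and $\I[O:O']=\D(\sX+\sY)$.
\item[(d)] Up to a bijection, $m$ observations through $\sY$ form one
observation through $\sY^m$. Moreover $\D(\sY^m)\le m\D(\sY)$ and
$\D(\sY^2)=2\D(\sY)-\D(\sY+\sY)$.
\item[(e)] $2\D(\sX+\sY)\le\D(\sX+\sY^2)+\D(\sY+\sY)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the chain rule. The first claim in (b) holds because adding
an independent variable cannot lower entropy. For the second, apply (a)
to $\sX+\sY$, and condition on $(\pi_HX,\pi_HY)$ in place of
$\pi_H(X+Y)$.

For (c), the variable $U+X$ is uniform and independent of $(X,S,Y,T)$.
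Hence $\h(\pi_HU\mid O)=\h(\pi_HX\mid S)$. Also $\h(O)=\dim G+\h(S)$,
$\h(O')=\dim G+\h(T)$ and $\h(O,O')=\dim G+\h(X+Y,S,T)$.

For (d), add the first observed value to each of the others.
Observations are independent given $U$. So their information about $U$
is subadditive, and two observations $P,Q$ through $\sY$ satisfy
$\I[U:P,Q]=\I[U:P]+\I[U:Q]-\I[P:Q]$. Part (e) is the general inequality
$\I[O:P]+\I[O:Q]\le\I[O:P,Q]+\I[P:Q]$.
\end{proof}

\noindent\textbf{Additive combinatorics.}
The Ruzsa distance of $G$-valued variables is
$d[X;Y]=\h(X'+Y')-\frac12\h(X)-\frac12\h(Y)$, where $X',Y'$ are
independent copies of $X,Y$. We use two results from \cite{GGMT}.

\begin{fact}[Entropic Balog--Szemer\'edi--Gowers,
{\cite[Lemma A.2]{GGMT}}]\label{fact:bsg}
For jointly distributed $X,Y\in G$ and $Z=X+Y$,
\[
  \E_{z\sim Z}\,d[(X\mid Z=z);(Y\mid Z=z)]
  \le3\,\I[X:Y]+2\h(Z)-\h(X)-\h(Y).
\]
\end{fact}

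\begin{fact}[Polynomial Freiman--Ruzsa,
{\cite[Theorem 1.8]{GGMT}}]\label{fact:pfr}
For $G$-valued $X,Y$ there is $H\le G$ with $d[X;U_H]\le6\,d[X;Y]$,
where $U_H$ is uniform on $H$. Consequently,
\[
  |\dim H-\h(X)|\le12\,d[X;Y]
  \qquad\text{and}\qquad
  \h(\pi_HX)\le12\,d[X;Y].
\]
\end{fact}

The two consequences follow from
$\h(X+U_H)=\h(\pi_HX)+\dim H\ge\max(\h(X),\dim H)$.

\section{Lower bound for XOR functions in the message passing model}

Section~\ref{sec:sim} reduces the simulation of protocols to a mixing
property of sources. Section~\ref{sec:sum} proves the contraction
inequality, and Section~\ref{sec:mix} deduces the mixing property from
it.

\subsection{Simulation}\label{sec:sim}

The simulation splits the players into two groups, each of which has an
almost uniform sum. The next definition says that such a split can be
maintained. Write $\bar J=[k]\setminus J$.

\begin{definition}\label{def:mix}
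A pair $(\theta,\gamma)$ of positive numbers is \emph{$k$-mixing} if
there is a non-empty family $\mathcal J$ of non-empty proper subsets of
$[k]$ with the following property. For every $J\in\mathcal J$ and all
jointly $\theta$-spread $\sX_1,\dots,\sX_k$, over any space, there are
$J'\in\mathcal J$ and non-empty sets $I_1\subseteq J'$ and
$I_2\subseteq[k]\setminus J'$ such that, for $a=1,2$, the set $I_a$ lies
inside $J$ or inside $\bar J$, and
\[
  \D\Big(\sum_{j\in I_a}\sX_j\Big)\le\gamma\sum_{j=1}^k\D(\sX_j).
\]
\end{definition}

\begin{theorem}\label{thm:reduce}
Let $(\theta,\gamma)$ be $k$-mixing, and let $\Pi$ be a deterministic
blackboard protocol of cost $C\ge1$.
\begin{enumerate}
\item There is a randomized parity decision tree that, on every $z$,
samples the transcript of $\Pi$ on $\mu_z$ within statistical distance
$2\sqrt{\gamma C^3}$. It makes at most $C/(\theta k)$ queries in
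expectation.
\item If $\gamma\le1/(2048C^5)$, there is a deterministic parity
decision tree of depth at most $2C/(\theta k)$ that, on every $z$,
outputs the transcript of $\Pi$ on some input with sum $z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Pad $\Pi$ so that every run has exactly $C$ bits, and put $G=\F_2^n$. A
\emph{state} consists of a partial transcript, a subspace $H\le G$,
cosets $a_1,\dots,a_k$ of $H$ with $\sum_ja_j=z+H$, and a set
$J\in\mathcal J$. Let $B_j$ be the set of inputs of player $j$ that lie
in $a_j$ and are consistent with the partial transcript. These sets will
always be non-empty. Let $X_1,\dots,X_k$ be independent, with $X_j$
uniform on $B_j$. Define
\[
  \Phi=\sum_j(\dim H-\log|B_j|),\qquad \Delta=\Delta_J+\Delta_{\bar J},
\]
where $\Delta_I$ is the statistical distance between $\sum_{j\in I}X_j$
and the uniform distribution on the coset $\sum_{j\in I}a_j$. Enlarging
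a non-empty $I$ cannot increase $\Delta_I$. We start with the empty
transcript, $H=G$ and any $J\in\mathcal J$, so that $\Phi=\Delta=0$.

Each of the $C$ steps proceeds as follows. Let $M$ be the next bit,
viewed as a function of the speaker's variable $X_j$. Translate each
$X_j$ into $H$ by a fixed vector and regard it as a source $\sX_j$ over
$H$. The speaker's source has label $M$, and the others have constant
labels.
\begin{enumerate}
\item Choose $H'\le H$ maximizing $\sum_j\D(\sX_j/H')-\theta kd$, where
$d=\dim H-\dim H'$. Learn $z+H'$ with $d$ queries.
\item Choose $u$ uniformly among the $2^d$ cosets of $H'$ inside
$\sum_{j\in J}a_j$, and put $\bar u=u+z$. Let
\[
  \varphi=2^d\Pr\Big[\sum_{j\in J}X_j\in u\Big],\qquad
  \bar\varphi=2^d\Pr\Big[\sum_{j\in\bar J}X_j\in\bar u\Big].
\]
Continue with probability $\min(1,\varphi)\min(1,\bar\varphi)$, and
otherwise abort.
\item Sample the new cosets $a_j'=X_j+H'$ for $j\in J$, conditioned on
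their sum being $u$. Independently do the same for $\bar J$ and
$\bar u$. Sample $M$ conditioned on the speaker's new coset, and append
it to the transcript.
\item Replace $H$ by $H'$. Replace $J$ by the set $J'$ that
Definition~\ref{def:mix} gives for the sources $\sX_j|_{H'}$.
\end{enumerate}
The last item is legitimate. By Lemma~\ref{lem:basic}(a) and the choice
of $H'$, the sources $\sX_j|_{H'}$ are jointly $\theta$-spread. Ties are
broken in a fixed way, so $H'$, $J'$, $I_1$ and $I_2$ are determined by
the old state. After step $C$, output the transcript with probability
$\max(0,1-\Delta)$, and otherwise abort.

\smallskip
\noindent\emph{One step.}
Fix the old state. Let $\Phi',\Delta'$ be the new values, taken to be
zero after an abort. Each of $u,\bar u$ is uniform in its range, and
$\E[1-\min(1,\varphi)]$ is the statistical distance from uniform of the
sum over $J$ modulo $H'$. The same holds for $\bar J$. Thus
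\begin{equation}\label{eq:abort}
  \Pr[\text{abort in this step}]\le\Delta.
\end{equation}
Write $p_j=\Pr[X_j\in a_j']$. The probability of continuing with a given
tuple $(a_j')_{j\in J}$ is at most
\[
  2^{-d}\min(1,\varphi)\cdot\frac{\prod_{j\in J}p_j}{2^{-d}\varphi}
  \le\prod_{j\in J}p_j,
\]
and likewise for $\bar J$. The bit $M$ is drawn from its correct
conditional distribution. Hence, within either group, the labels of the
sources $\sX_j|_{H'}$ take each joint value with at most the probability
that they have under the independent $X_j$. We may therefore use the
independent $X_j$ to bound the expectation of any non-negative function
of the labels of one group.

Apply this to each term of $\Phi'$. We have $\sum_j\D(\sX_j)\le\Phi+1$,
and the maximum in item 1 is non-negative. So
\begin{equation}\label{eq:pot}
  \E\,\Phi'\le\sum_j\D(\sX_j|_{H'})
  =\sum_j\D(\sX_j)-\sum_j\D(\sX_j/H')\le\Phi+1-\theta kd.
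\end{equation}
Next apply it to the new values of $\Delta_{I_1}$ and $\Delta_{I_2}$,
whose sum bounds $\Delta'$. Pinsker's and Jensen's inequalities give
\begin{equation}\label{eq:delta}
  \E\,\Delta'\le\sum_{a=1,2}
  \sqrt{\D\Big(\sum_{j\in I_a}\sX_j|_{H'}\Big)}
  \le2\sqrt{\gamma(\Phi+1)}.
\end{equation}

\smallskip
\noindent\emph{Cost and abort probability.}
Sum \eqref{eq:pot} over the steps. The expected number of queries is at
most $C/(\theta k)$, and $\E\,\Phi\le t$ after $t$ steps. By
\eqref{eq:delta}, $\E\,\Delta\le2\sqrt{\gamma C}$ after each step. By
\eqref{eq:abort}, the total probability of aborting, including at the
very end, is at most $2C\sqrt{\gamma C}$.

\smallskip
\noindent\emph{Correctness.}
In one step, a given tuple of new cosets with sum $z+H'$ is chosen with
probability
\[
  \frac{2^d\prod_jp_j}{\max(1,\varphi)\max(1,\bar\varphi)}
  \le2^d\prod_jp_j.
\]
Including the bit $M$, a given new state is reached with probability at
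most $2^d\prod_j|B_j'|/|B_j|$. So a given sequence of states, ending in
$H,B_1,\dots,B_k$, has probability at most
$\frac{|G|}{|H|}\prod_j\frac{|B_j|}{|G|}$. In the final state, the
argument for \eqref{eq:abort} with $H'=\{0\}$ gives
\begin{equation}\label{eq:point}
  |H|\cdot\Pr\Big[\sum_jX_j=z\Big]=\E_u[\varphi\bar\varphi]\ge1-\Delta.
\end{equation}
The probability of following this sequence and then producing an output
is therefore at most
\[
  |G|\cdot\prod_j\frac{|B_j|}{|G|}\cdot\Pr\Big[\sum_jX_j=z\Big]
  =\mu_z(B_1\times\dots\times B_k).
\]
Different sequences end in disjoint boxes $B_1\times\dots\times B_k$,
since they first differ in a coset of the same subspace or in a bit of
the transcript. On each box, $\Pi$ has the transcript that we output. So
no transcript is output with more than its true probability. The
statistical distance thus equals the abort probability, which proves
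part 1.

\smallskip
\noindent\emph{The deterministic tree.}
Put $\lambda=1/(4C)$ and $\Psi=\Phi+\theta k\cdot(\text{number of
queries so far})$. We make the same queries but pick the new state
ourselves. After $t$ steps we maintain $\Delta\le\lambda$ and
$\Psi\le t(1-2\lambda)^{-t}\le2t$.

Before a step we have $\Phi+1\le2C$, so \eqref{eq:delta} gives
$\E\,\Delta'\le\lambda^2$. By \eqref{eq:abort} and Markov's inequality,
the new states with $\Delta'\le\lambda$ have total probability at least
$1-2\lambda$. By \eqref{eq:pot}, one of them has
$\Phi'\le(\Phi+1-\theta kd)/(1-2\lambda)$. Pick it. Then
$\Psi'\le(\Psi+1)/(1-2\lambda)$, as required. At the end $\Psi\le2C$,
which bounds the depth. By \eqref{eq:point}, the final box contains an
input with sum $z$.
\end{proof}

\subsection{Bounding the deficiency of a sum}\label{sec:sum}

\begin{theorem}\label{thm:contract}
There are absolute constants $\kappa\ge1$ and $\beta>0$ such that, if
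$\sX$ is $\theta$-spread with $0<\theta\le1$, then every source $\sY$
over the same space satisfies
\[
  \D(\sX+\sY)\le\kappa\,\theta^\beta\,\D(\sY).
\]
\end{theorem}

\subsubsection{Structural properties}

Define $\rho(\sY)=\D(\sY+\sY)/\D(\sY)$, with $\rho(\sY)=0$ if
$\D(\sY)=0$. By Lemma~\ref{lem:basic}(b), $\rho(\sY)\le1$.

\begin{lemma}\label{lem:step}
Suppose $\sY^{64}$ is $\frac12$-spread and $\rho(\sY)>0$. Then
$\rho(\sZ)>1.001\,\rho(\sY)$ for some
$\sZ\in\{\sY+\sY,\ \sY^2,\ \sY^{32}\}$.
\end{lemma}

\begin{proof}
Suppose not. Put $N=\dim G$ and
\[
  s=\D(\sY+\sY)>0,\qquad s_4=\D(\sY+\sY+\sY+\sY),\qquad
  s'=\D(\sY^2+\sY^2).
\]
By Lemma~\ref{lem:basic}(c),(d) and data processing, $s'\ge s$. By our
assumption and Lemma~\ref{lem:basic}(d),
\begin{equation}\label{eq:tight}
  s'+s_4\le1.001\,\rho(\sY)\big(\D(\sY^2)+\D(\sY+\sY)\big)=2.002\,s.
\end{equation}

\noindent\emph{Finding subspaces.}
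Take four independent copies $(Y_i,T_i)$ of $\sY$. Put
$T=(T_1,\dots,T_4)$ and
\[
  Z_1=Y_1+Y_2,\quad Z_2=Y_1+Y_3,\quad Z_3=Y_2+Y_3,\quad
  \Lambda=(Y_1+Y_2+Y_3+Y_4,\ T).
\]
The chain rule gives $\h(Z_1\mid\Lambda)=2(N-s)-(N-s_4)$. The pair
$(Z_2,\Lambda)$ is in bijection with
\[
  \omega=(Y_1+Y_3,\ Y_2+Y_4,\ T),
\]
and $\h(Z_1\mid\omega)=N-s'$. By \eqref{eq:tight},
\[
  \I[Z_1:Z_2\mid\Lambda]=s'+s_4-2s\le0.002\,s.
\]
Permuting the copies shows that $\I[Z_1:Z_3\mid\Lambda]$ has the same
value, and that the three entropies $\h(Z_i\mid\Lambda)$ are equal. Note
that $Z_1+Z_3=Z_2$. Apply Fact~\ref{fact:bsg} to $Z_1,Z_3$ for each
value of $\Lambda$, and average:
\[
  \E_\omega\,d[(Z_1\mid\omega);(Z_3\mid\omega)]\le0.006\,s.
\]
Fact~\ref{fact:pfr} now gives a subspace $H_\omega$ for each value of
$\omega$. Writing $\pi$ for $\pi_{H_\omega}$, we have
\begin{equation}\label{eq:sub}
  \E\codim H_\omega\ge s'-0.072\,s\ge0.928\,s,\qquad
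  \h(\pi Z_1\mid\omega)\le0.072\,s.
\end{equation}

Consider the two observations through $\sY^2$ given by
\[
  P=(U+Y_1,\ Y_1+Y_3,\ T_1,T_3),\qquad
  Q=(U+Y_2,\ Y_2+Y_4,\ T_2,T_4),
\]
and let $V=\pi U$. Given $\omega$, the variables $Y_1$ and $Y_2$ are
independent. So $\pi Y_1$ and $\pi Y_2$ each have conditional entropy at
most that of their sum $\pi Z_1$. Hence
\begin{equation}\label{eq:know}
  \h(V\mid P,\omega)\le0.072\,s,\qquad\h(V\mid Q,\omega)\le0.072\,s.
\end{equation}

\noindent\emph{Learning $V$ from fresh observations.}
Let $P_1,\dots,P_{16},Q_1,\dots,Q_{16}$ be observations through $\sY^2$.
By the chain rule and our assumption on $\sY^{32}$,
\[
  \sum_{a,b=1}^{16}\I[P_a:Q_b\mid P_{<a},Q_{<b}]
  =\D(\sY^{32}+\sY^{32})\le2\rho(\sY)\cdot32\,\D(\sY)=64\,s.
\]
One of the 256 terms is at most $s/4$. Thus $\I[P:Q\mid W]\le s/4$,
where $W$ is a tuple of at most 60 further observations through $\sY$.
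The variable $\omega$ consists of a function of $P$ and a function of
$Q$, so also $\I[P:Q\mid W,\omega]\le s/4$.

Any three variables satisfy
$\h(V)\le\I[P:Q]+\h(V\mid P)+\h(V\mid Q)$. Conditioning on $(W,\omega)$
and using \eqref{eq:know}, we get
\[
  \h(V\mid W,\omega)\le0.25\,s+0.144\,s=0.394\,s.
\]
On the other hand, $\sY^{64}$ is $\frac12$-spread. By
Lemma~\ref{lem:basic}(c), every fixed $H$ has
$\h(\pi_HU\mid W)\ge\frac12\codim H$. Since $\omega$ is independent of
$(U,W)$, \eqref{eq:sub} gives $\h(V\mid W,\omega)\ge0.464\,s$. This is a
contradiction.
\end{proof}

Put $\alpha=\frac16\log1.001$.

\begin{lemma}\label{lem:ratio}
If $\sY^M$ is $\frac12$-spread, then $\rho(\sY)\le2M^{-\alpha}$.
\end{lemma}

\begin{proof}
Suppose an observation through one source can be generated from an
observation through a $\frac12$-spread source, using independent
randomness. Then the first source is also $\frac12$-spread, by
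Lemma~\ref{lem:basic}(c) and data processing.

We show by induction on $t$ that $M\ge64^t$ implies
$\rho(\sY)\le1.001^{-t}$. This is clear if $t=0$ or $\rho(\sY)=0$.
Otherwise take $\sZ$ from Lemma~\ref{lem:step}. An observation through
$\sZ$ can be generated from 32 observations through $\sY$. Hence
$\sZ^{64^{t-1}}$ is $\frac12$-spread, and
$1.001\,\rho(\sY)<\rho(\sZ)\le1.001^{-(t-1)}$. Taking
$t=\lfloor\frac16\log M\rfloor$ proves the lemma.
\end{proof}

\subsubsection{Contraction by a spread source}

Put $\kappa_0=2+2/(2^\alpha-1)$.

\begin{lemma}\label{lem:two}
Let $\sY$ be $p$-spread. For every source $\sX$ and every $0<\tau\le1$,
\[
  \D(\sX+\sY)\le\frac{2p}{\tau^2}\,\D(\sX)+\kappa_0\tau^\alpha\,\D(\sY).
\]
\end{lemma}

\begin{proof}
If $p=0$ or $p>\tau^2$, this follows from Lemma~\ref{lem:basic}(b).
Otherwise let $M$ and $m$ be the largest powers of two not exceeding
$\tau/p$ and $\tau^2/p$ respectively. Then $1\le m\le M$,
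$1/m\le2p/\tau^2$ and $m/M\le2\tau$.

Choose $H$ maximizing $\D(\sY^M/H)-\frac12\codim H$. The maximum is
non-negative, so $\codim H\le2\D(\sY^M)\le2M\,\D(\sY)$. Put
$\sX_0=\sX|_H$ and $\sY_0=\sY|_H$. By Lemma~\ref{lem:basic}(b) and the
spreadness of $\sY$,
\begin{equation}\label{eq:cut}
  \D(\sX+\sY)\le p\codim H+\D(\sX_0+\sY_0)
  \le2\tau\,\D(\sY)+\D(\sX_0+\sY_0).
\end{equation}

By the choice of $H$ and Lemma~\ref{lem:basic}(a), the source
$(\sY^M)|_H$ is $\frac12$-spread. It has the same value as $\sY_0^M$,
and their labels determine each other. So $\sY_0^M$ is
$\frac12$-spread. For $2^i\le M$ let $\sZ_i=\sY_0^{2^i}$. Then
$\sZ_i^{M/2^i}$ is $\frac12$-spread, and Lemma~\ref{lem:ratio} gives
\[
  \D(\sZ_i+\sZ_i)\le2(2^i/M)^\alpha\,\D(\sZ_i)
  \le2^{i+1}(2^i/M)^\alpha\,\D(\sY).
\]
Set $g_i=2^{-i}\D(\sX_0+\sZ_i)$. By Lemma~\ref{lem:basic}(e),
$g_i\le g_{i+1}+(2^i/M)^\alpha\D(\sY)$. Also $g_{\log m}\le\D(\sX)/m$.
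Summing over $0\le i<\log m$ gives
\[
  \D(\sX_0+\sY_0)=g_0
  \le\frac{\D(\sX)}m+\frac{(m/M)^\alpha}{2^\alpha-1}\,\D(\sY).
\]
Substitute this into \eqref{eq:cut}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contract}]
Build a chain $G=H_0>H_1>\dots>H_t=\{0\}$ by choosing $H_i$, among the
proper subspaces of $H_{i-1}$, to maximize
\[
  p_i=\frac{\D(\sY/H_i)-\D(\sY/H_{i-1})}{n_i},\qquad
  n_i=\dim H_{i-1}-\dim H_i.
\]
Then $p_1\ge\dots\ge p_t\ge0$. Indeed, if $p_{i+1}>p_i$, then $H_{i+1}$
would have been a better choice than $H_i$.

Define the layers $\sX_i=(\sX|_{H_{i-1}})/H_i$ and
$\sY_i=(\sY|_{H_{i-1}})/H_i$. By Lemma~\ref{lem:basic}(a) and the choice
of $H_i$, the source $\sY_i$ is $p_i$-spread and $\D(\sY_i)=p_in_i$.
These deficiencies add up to $\D(\sY)$. For every $l$,
\[
  \sum_{i\le l}\D(\sX_i)=\D(\sX/H_l)\le\theta\sum_{i\le l}n_i.
\]
Since the $p_i$ are non-increasing and non-negative, summation by parts
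gives
\[
  \sum_ip_i\D(\sX_i)\le\theta\sum_ip_in_i=\theta\,\D(\sY).
\]
Repeated use of Lemma~\ref{lem:basic}(b), followed by
Lemma~\ref{lem:two} on each layer, now yields
\[
  \D(\sX+\sY)\le\sum_i\D(\sX_i+\sY_i)
  \le\Big(\frac{2\theta}{\tau^2}+\kappa_0\tau^\alpha\Big)\D(\sY).
\]
Take $\tau=\theta^{1/3}$, $\beta=\alpha/3$ and $\kappa=\kappa_0+2$.
\end{proof}

\subsection{Mixing}\label{sec:mix}

Given sources $\sX_j=(X_j\mid S_j)$ and a non-empty set $L\subseteq[k]$,
let $\sX_L=(X_i\mid i,S_i)$ with $i$ uniform in $L$. Then $\D(\sX_L/H)$
and $\D(\sX_L+\sY)$ are the averages over $j\in L$ of $\D(\sX_j/H)$ and
$\D(\sX_j+\sY)$ respectively.

\begin{lemma}\label{lem:mix1}
Let $k\ge4$, $0<\gamma\le1$ and
$\theta=\frac15(\gamma^{7/k}/\kappa)^{1/\beta}$. Then $(\theta,\gamma)$
is $k$-mixing.
\end{lemma}

\begin{proof}
Let $\mathcal J$ contain the single set
$J=\{1,\dots,\lfloor k/2\rfloor\}$, and take $J'=I_1=J$ and
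$I_2=\bar J$. Consider either group. Its size $g$ is at least
$\lfloor k/2\rfloor\ge2k/5$.

Let $\sY$ be the source of any one member, and let $L$ be the set of
unused members. As long as $|L|\ge g/2\ge k/5$, the source $\sX_L$ is
$5\theta$-spread. By Theorem~\ref{thm:contract}, some $j\in L$ then has
$\D(\sX_j+\sY)\le\gamma^{7/k}\D(\sY)$. Add $\sX_j$ to $\sY$ and remove
$j$ from $L$. This can be done
$\lfloor g/2\rfloor\ge\lfloor k/4\rfloor\ge k/7$ times, so the
deficiency is multiplied by at most $\gamma$. Adding the remaining
members does not increase it.
\end{proof}

For the sharp constant we need $\theta$ close to one. We get there by
adding the players in blocks of constant size.

\begin{lemma}\label{lem:mix2}
For every $0<\delta<1$ there is $A'_\delta$ such that
$(1-\delta,\gamma)$ is $k$-mixing whenever $0<\gamma\le\frac12$ and
$k\ge A'_\delta\log(1/\gamma)$.
\end{lemma}

\begin{proof}
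Choose an integer $t$ with $\kappa(50/(\delta t))^\beta\le\frac12$. Put
$m=2^t+1$ and $b=\lceil\log(1/\gamma)\rceil$. Take $A'_\delta$ large
enough that $1+bm\le\delta k/8$.

Let $\sX_1,\dots,\sX_k$ be jointly $(1-\delta)$-spread. In a quotient of
dimension $N$, their conditional entropies sum to at least $\delta kN$,
and each is at most $N$. Therefore
\begin{equation}\label{eq:rest}
  \sX_L\text{ is }(1-\delta/2)\text{-spread whenever }
  |L|\ge(1-\delta/2)k.
\end{equation}

Fix $L$ with $|L|\ge(1-3\delta/8)k$, and draw $m$ distinct players from
$L$ in random order. Let $\sZ_l$ be the source whose value is the sum of
the first $l$ values, and whose label lists those players and their
labels. We claim that $\sZ_m$ is $50/(\delta t)$-spread.

To see this, pass to any quotient, say of dimension $N$. Statement
\eqref{eq:rest} remains true there. Let $h_l$ be the conditional entropy
of $\sZ_l$ in this quotient. It is non-decreasing in $l$ and at most
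$N$. So some $l\in\{1,2,4,\dots,2^{t-1}\}$ has $h_{2l}-h_l\le N/t$.

Let $\omega$ list the first $2l$ players and their labels. Let $Y$ and
$Y'$ be the sums of the first $l$ and the next $l$ values. They are
independent given $\omega$, and
\[
  \E_\omega\,d[(Y\mid\omega);(Y'\mid\omega)]=h_{2l}-h_l\le N/t.
\]
Fact~\ref{fact:pfr} gives subspaces $H_\omega$, with quotient maps
$\pi$, such that
\[
  w:=\E\codim H_\omega\ge N-h_l-12N/t,\qquad
  \h(\pi Y\mid\omega)\le12N/t.
\]
Let $X$ be the value of the player in position $2l+1$, and let $\sigma$
be that player's name and label. Given $\omega$, the pair $(X,\sigma)$
is independent of $Y$, and \eqref{eq:rest} applies to it. Hence
\[
  h_l+\frac Nt\ge h_{l+1}=\h(X+Y\mid\omega,\sigma)
  \ge\h(\pi X\mid\omega,\sigma)+\h(Y\mid\pi Y,\omega)
  \ge\frac{\delta w}2+h_l-\frac{12N}t.
\]
Thus $w\le26N/(\delta t)$, and
$N-h_m\le N-h_l\le w+12N/t\le50N/(\delta t)$. This proves the claim.

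By Theorem~\ref{thm:contract} and averaging, for every source $\sY$
there are $m$ players in $L$ whose addition to $\sY$ at least halves its
deficiency. Let $\mathcal J$ consist of the non-empty sets of size at
most $\delta k/8$. Given $J\in\mathcal J$, form $I_1$ from one player
outside $J$ and $b$ successive such blocks of unused players outside
$J$. Form $I_2$ in the same way outside $J\cup I_1$. At most
$3\delta k/8$ players are ever excluded, so the claim applies each time.
Finally take $J'=I_1$.
\end{proof}

\section{Parity queries \& communication}

It remains to choose the parameters and to pass from sampling
transcripts to computing functions.

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
The tree first samples all the coins of $\Pi$, which makes $\Pi$
deterministic. Put $\gamma=\epsilon^2/(4C^3)$, so that the error in
Theorem~\ref{thm:reduce}(1) is $\epsilon$. Lemma~\ref{lem:mix1} provides
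a $k$-mixing pair with
\[
  1/\theta=5\kappa^{1/\beta}(4C^3/\epsilon^2)^{7/(\beta k)}
  \le A\,(C/\epsilon)^{A/k}
\]
for an absolute constant $A$. This proves part 1. Part 2 follows from
Lemma~\ref{lem:mix2}, since $\log(1/\gamma)\le5\log(C/\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the upper bound, the players run a parity decision tree using public
coins. They add up their answers to each query along a spanning tree and
send the result back. This costs at most $2k$ bits per query.

For the lower bound it suffices to treat the blackboard model. A
constant number of repetitions gives a protocol of cost
$C=O(R(f^{\oplus k}))$ and error $1/10$. Apply
Theorem~\ref{thm:sim}(1) with $\epsilon=1/20$, and read the answer off
the sampled transcript. Stop the tree if it exceeds $10q$ queries. On
each input in the domain of $f$, the error is at most
$1/10+1/20+1/10<1/3$. Put $c=C/k$. Since $k^{1/k}\le2$,
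\[
  r\le10q=O\big(c\,(kc)^{A/k}\big)=O\big(c^{1+A/k}\big).
\]
Hence $c=\Omega(r^{k/(k+A)})$. If $k\ge\log r$, then
$r^{A/(k+A)}\le2^A$, and so $c=\Omega(r)$.

For deterministic protocols, use Theorem~\ref{thm:reduce}(2) and
Lemma~\ref{lem:mix1} with $\gamma=1/(2048C^5)$. The resulting tree is
always correct, and after enlarging $A$ its depth is $O(c^{1+A/k})$. The
same calculation completes the proof.
\end{proof}

\end{document}
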